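\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Abreu's equation with Guillemin and cusp faces]{Abreu's equation with Guillemin and cusp boundary conditions in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Abreu's equation $\sum_{i,j}\p_i\p_ju^{ij}=-A$ on a simple convex polytope $P\subset\R^n$, for arbitrary $A\in C^\infty(\ol P)$. A complete cusp is prescribed along some pairwise disjoint $(n-1)$-faces, and the Guillemin boundary condition along the others. We prove that a solution exists if and only if $P$ is uniformly stable and each cusp face satisfies a weighted stability condition. For toric manifolds with a smooth invariant divisor, this proves the uniform version of the conjecture of Sz\'ekelyhidi and Apostolov--Auvray--Sektnan on extremal K\"ahler metrics of Poincar\'e type. The case without cusps solves the Guillemin problem for Abreu's equation on every simple polytope. The main step is an estimate at a cusp face that is uniform over all scales.
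\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the solvability of the boundary value problem
\begin{align}
&\sum_{i,j=1}^n\frac{\p^2u^{ij}}{\p x_i\p x_j}=-A\quad\text{in }P\subset\R^n,\label{abreu}\\
&u-\sum_{i=1}^Nl_i\ln l_i\in C^\infty(\ol P\setminus Z),\label{guil}\\
&C^{-1}D^2u_0\le D^2u\le CD^2u_0\ \text{ for some }C,\qquad u_0=\sum_{i=1}^Nl_i\ln l_i-\sum_{j=1}^{N'}\ln m_j.\label{cusp}
\end{align}
Here $n\ge2$, $(u^{ij})=(D^2u)^{-1}$, $A\in C^\infty(\ol P)$, and
\[
P=\{l_1>0,\dots,l_N>0,\ m_1>0,\dots,m_{N'}>0\}
\]
is a bounded simple polytope. The affine functions $l_i$ and $m_j$ define its closed $(n-1)$-faces. We call $F_i=\ol P\cap\{l_i=0\}$ a \emph{Guillemin face} and $Z_j=\ol P\cap\{m_j=0\}$ a \emph{cusp face}. The set $Z=\bigcup Z_j$ may be empty.

Let $d\sigma$ be the measure on $\p P$ with $dl_i\wedge d\sigma=\pm dx$ on $F_i$ and $d\sigma=0$ on $Z$. Similarly, define $dy$ on $Z_j$ by $dm_j\wedge dy=\pm dx$, and $d\sigma_j$ on $Z_j\cap F_i$ by $dl_i\wedge d\sigma_j=\pm dy$. Following Donaldson \cite{D02}, put
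\[
L(f)=\int_{\p P}f\,d\sigma-\int_PAf\,dx,\qquad L_j(f)=\int_{\p Z_j}f\,d\sigma_j-\int_{Z_j}Af\,dy.
\]

\begin{definition}
A linear functional $\mathcal L$ on the continuous functions on a closed polytope is \textbf{stable} if there is $\lambda>0$ such that every continuous convex $f$ satisfies
\[
\mathcal L(f)\ge\lambda\|f\|,\qquad\text{where }\|f\|=\inf_{\ell\text{ affine}}\int|f-\ell|.
\]
\end{definition}

This is uniform K-stability in the toric sense. A stable functional vanishes on affine functions.

Suppose that $P$ is a Delzant polytope with primitive defining functions. Let $M$ be its toric manifold and $D$ the divisor lying over $Z$. By Guillemin \cite{G} and Abreu \cite{A}, a solution of \eqref{abreu}--\eqref{cusp} gives a complete K\"ahler metric on $M\setminus D$ whose suitably normalized scalar curvature is $A$. The metric is extremal when $A$ is affine.

For $Z=\emptyset$ and $n=2$, existence theorems were proved by Donaldson \cite{D09} and Chen--Li--Sheng \cite{CLS}. For Delzant polytopes of any dimension they follow from the estimates of Chen--Cheng \cite{CC}; see \cite{He} for affine $A$ and \cite{LLS,DJL} for general $A$. These proofs take place on the compact manifold $M$. Huang and Shen \cite{HS} asked for a theory on the polytope itself, for general $A$. As a first step, they solved the associated Monge--Amp\`ere problem on every simple polytope.

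Much less is known when $Z\ne\emptyset$. Donaldson \cite[Section 7]{D02} predicted that an unstable polytope breaks into pieces whose new faces carry no boundary measure, and that the stable pieces admit complete extremal metrics; see also \cite[Section 4]{Sz08}. Sz\'ekelyhidi \cite{Sz06} conjectured a stability criterion for the existence of an extremal metric of Poincar\'e type on the complement of a smooth divisor. Auvray \cite{Au} found that the divisor must itself be extremal and satisfy a numerical constraint. Apostolov, Auvray and Sektnan \cite{AAS} then stated a precise toric conjecture, whose conditions are those of Corollary \ref{cor1} below. They also found complete extremal metrics that are not of Poincar\'e type. To our knowledge, existence has been known only for explicit families \cite{Sz06,ACG,Se18,AAS} and for perturbations of known solutions, as in \cite{Se23}.

There are two difficulties. The Chen--Cheng estimates are global, and the reference geometry degenerates at a cusp. Moreover, stability of $L$ bounds only $\int_Pu$, and this gives no uniform information on the thin regions $\{m_j\approx s\}$ as $s\to0$. Our main result is the following.

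\begin{theorem}\label{main}
Let $P$ be a simple polytope whose cusp faces are pairwise disjoint, and let $A\in C^\infty(\ol P)$. Then \eqref{abreu}--\eqref{cusp} has a solution if and only if
\begin{itemize}
\item[(S1)] $L$ is stable, and
\item[(S2)] for each $j$ there is an affine function $a_j>0$ on $Z_j$ such that the functional
\[
f\longmapsto L_j(a_jf)-2\int_{Z_j}f\,dy
\]
is stable on $Z_j$.
\end{itemize}
The solution is unique up to an affine function. In affine coordinates $(x_1,y)$ with $x_1=m_j$, it satisfies, near $Z_j$,
\begin{equation}\label{expansion}
u=\sum_il_i\ln l_i-a_j(y)\ln x_1+v,\qquad|(x_1\p_1)^kD_y^\alpha v|\le C_{k,\alpha}\quad\text{for all }k,\alpha.
\end{equation}
\end{theorem}

The function $a_j$ is determined by the linear equations $L_j(a_j\ell)=2\int\ell\,dy$ for affine $\ell$; see \eqref{posdef}. For $Z=\emptyset$, condition (S2) is empty and the theorem answers the question in \cite{HS}. Metrics of Poincar\'e type correspond to constant $a_j$.

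\begin{corollary}\label{cor1}
Let $M$ be a compact toric K\"ahler manifold with moment polytope $P$, and let $D$ be a smooth invariant divisor with image $Z$. Let $A$ be the affine function for which $L$ vanishes on affine functions, and let $A_j$ be the corresponding function for $(Z_j,d\sigma_j)$. The K\"ahler class contains an invariant extremal metric of Poincar\'e type on $M\setminus D$ if and only if
\begin{itemize}
\item[(i)] $L$ is stable;
\item[(ii)] each functional $f\mapsto\int_{\p Z_j}f\,d\sigma_j-\int_{Z_j}A_jf\,dy$ is stable;
\item[(iii)] each $A_j-A|_{Z_j}$ is a positive constant.
\end{itemize}
\end{corollary}

\begin{corollary}\label{cor2}
If $n=2$, the cusp edges are disjoint, and $A\ge0$ on $Z$, then \textup{(S1)} implies \textup{(S2)}. In particular, if $M$ is a toric surface, $D$ is a smooth invariant divisor and $L$ is stable with $A$ constant, then $M\setminus D$ carries a complete K\"ahler metric of constant scalar curvature.
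\end{corollary}

Existence away from $Z$ requires neither disjointness nor (S2).

\begin{theorem}\label{second}
Let $P$ be simple, let $Z$ be any union of $(n-1)$-faces, and suppose that $L$ is stable. Then \eqref{abreu}--\eqref{guil} has a solution which satisfies \eqref{cusp} on each compact subset of $\ol P\setminus Z$, and
\begin{equation}\label{weak}
\int_Pu^{ij}f_{ij}\,dx=L(f)\qquad\text{for all }f\in C^\infty(\ol P).
\end{equation}
\end{theorem}

\begin{remark}
We use uniform stability throughout, whereas \cite{D02,AAS} ask only for strict positivity. For general compact manifolds, strict positivity on test configurations does not imply existence \cite{Liu}. We do not decide whether the solution in Theorem \ref{second} is complete when cusp faces intersect or when (S2) fails.
\end{remark}

We now describe the proof. Put $w=\det(u^{ij})$. Near the Guillemin faces we use the convex function
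\[
g(p)=\sup_{x\in P}\{u(x)+(p-x)\cdot Du(x)+\tau\ln w(x)\}.
\]
For $\tau>0$ it is finite beyond the Guillemin faces, so interior bounds for $g$ give boundary bounds for $u$ and $w$. We obtain them by an Alexandrov--Bakelman--Pucci contact argument. Higher regularity then follows from the integral estimates of Chen--Cheng, localized by comparison with a smaller polytope in the manner of Tsuji \cite{T}.

At a cusp face we compare $u$ with $u\circ\Phi_\delta$, where $\Phi_\delta$ is an affine contraction of $P$ that moves the face by $\delta a_j$. This bounds the K-energy of the layer left uncovered. The logarithmically divergent terms from the Guillemin faces cancel, and what remains is essentially the weighted K-energy of the cross-sections, which is coercive by (S2). Auvray \cite{Au} used the K-energy of cross-sections to study metrics already known to be of Poincar\'e type. Here it gives an $L^1$ bound for $u+a_j\ln m_j$ at every scale, with no previous control of the geometry. A maximal inequality across scales, applied to $g$, makes this bound pointwise.

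Section 2 introduces complex coordinates and proves necessity and uniqueness. Section 3 treats the Guillemin faces and proves Theorem \ref{second}. Section 4 treats the cusp faces and ends with the proofs of Theorem \ref{main} and its corollaries. Two calculus lemmas are collected in the Appendix.

\section{Preliminaries}

\subsection{Complex coordinates}
Let $\xi=Du$ and let $\phi(\xi)=x\cdot\xi-u$ be the Legendre transform. Then $D^2\phi=(u^{ij})$ and $dx=w\,d\xi$. Since $u^{ij}/w$ is divergence free, \eqref{abreu} is equivalent to
\begin{equation}\label{lap}
\Delta\ln w=-A,\qquad\text{where }\Delta f=\phi^{ij}f_{\xi_i\xi_j}=\p_i(u^{ij}\p_jf).
\end{equation}

By \emph{vertex coordinates} we mean the $n$ defining functions that vanish at a vertex, used as affine coordinates $x_1,\dots,x_n$. There is $c_0>0$ such that each $x\in\ol P$ has a vertex for which all the remaining defining functions are at least $c_0$ at $x$. We call such a vertex \emph{adapted} to $x$.

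In vertex coordinates put $|z_k|^2=e^{\xi_k}$, and regard functions of $\xi$ as torus-invariant functions of $z$. Then $\Delta$ is the complex Laplacian of $\omega=\sqrt{-1}\p\bar\p\phi$, and
\[
x_k=z_k\phi_{z_k},\qquad\det(\phi_{i\bar j})=w\prod_k|z_k|^{-2}.
\]
We use the following standard facts \cite{G,A,D08}, which are local and need no lattice. If $Z=\emptyset$, then \eqref{guil}--\eqref{cusp} hold exactly when, for every vertex, $\phi$ extends to a smooth strictly plurisubharmonic function on $\mathbb C^n$. Smooth functions on $\ol P$ are then the functions that are smooth in all these charts. The closed unit polydiscs already cover $\ol P$, because the sets $\{\xi_1,\dots,\xi_n\le0\}$ are the normal cones of $P$.

In general the same description holds locally on $\ol P\setminus Z$. There $u^{ij}$ is smooth, with $u^{ij}\p_jl_k=0$ and $\p_iu^{ij}\p_jl_k=1$ on $F_k$. Two integrations by parts give
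\begin{equation}\label{ibp}
\int_Pu^{ij}f_{ij}\,dx=L(f)
\end{equation}
whenever $f=f_1+f_2u$, with $f_1,f_2$ smooth and vanishing near $Z$.

Suppose that $Z_j$ meets no other cusp face. Near $Z_j$ we use affine coordinates $(x_1,y)$ with $x_1=m_j$, $dx=dx_1dy$, and origin in the relative interior of $Z_j$. The faces $F_i$ meeting $Z_j$ are called \emph{side faces}. Patching the fields $\p/\p m_j$ of the adapted vertex coordinates by a partition of unity, we obtain a smooth vector field $Y$ near $Z_j$ with
\[
Y(x_1)=1,\qquad Y(l_i)=0\ \text{ near each side face }F_i.
\]

\subsection{The necessary conditions}

\begin{prop}\label{nec}
Let the cusp faces be disjoint. If \eqref{abreu}--\eqref{cusp} has a solution, then \textup{(S1)} and \textup{(S2)} hold, and the solution is unique up to an affine function.
\end{prop}

\begin{proof}
Near $Z_j$, in adapted vertex coordinates with $x_1=m_j$, the matrix $D^2u$ is comparable to $\operatorname{diag}(x_1^{-2},x_2^{-1},\dots,x_n^{-1})$. Integrating $u_{11}$ and $u_{1k}$ in $x_1$ from a fixed level, we find for small $x_1$ that
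\begin{equation}\label{rough}
-u_1\approx x_1^{-1},\qquad u\approx|\ln x_1|,\qquad|u_k|\le Cx_k^{-1/2}|\ln x_1|\quad(k\ge2).
\end{equation}

Let $\eta_s$ be a standard cutoff, equal to $0$ where some $m_j<s$ and to $1$ where all $m_j>2s$. Apply \eqref{ibp} to $\eta_sf$ with $f\in C^\infty(\ol P)$. The terms with derivatives of $\eta_s$ are $O(s)$, so \eqref{weak} holds. Since $(u^{ij})\ge c\operatorname{dist}(x,\p P)^2I$, Lemma \ref{convex}(iv) gives (S1).

If $\tilde u$ is another solution, apply \eqref{ibp} for both solutions to $\eta_s(u-\tilde u)$. By \eqref{rough} the cutoff terms are $O(s|\ln s|)$. Hence $\int(u^{ij}-\tilde u^{ij})(u_{ij}-\tilde u_{ij})=0$. The integrand is negative wherever the Hessians differ, which proves uniqueness.

For (S2) we use the coordinates $(x_1,y)$. By \eqref{cusp}, the restriction of $u$ to a slice $\{x_1=s\}$ differs from an affine function by a bounded amount. Together with \eqref{rough}, this gives a sequence $s\to0$ along which $u/|\ln s|$ converges, uniformly on $\{s\le x_1\le2s\}$, to an affine function $a(y)>0$.

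Let $f(y)$ be smooth. Let $\eta(x_1)$ be a cutoff supported in $[s,2s_0]$ and equal to $1$ on $[2s,s_0]$, with $s_0$ small and fixed. The field $X=\eta fY$ is tangent to $\p P$, and $X\cdot Du$ is smooth. Insert it in \eqref{ibp} and use $u^{ij}u_{ijk}=-\p_k\ln w$:
\[
\int_P\big(u^{ij}X^k_{ij}u_k+\operatorname{div}X\,\ln w\big)dx=L(X\cdot Du).
\]
By \eqref{rough}, the first term on the left is $\int\eta\,(Y\cdot Du)u^{ij}f_{ij}+O(1)$. The second is $-2|\ln s|\int f\,dy+O(1)$, because $\ln w=2\ln x_1+\sum\ln l_i+O(1)$. After one integration by parts, the right side is $-|\ln s|L_j(af)+o(|\ln s|)$. Therefore
\[
L_j(af)-2\int_{Z_j}f\,dy=\lim\frac1{|\ln s|}\int_P\eta\,(-Y\cdot Du)\,u^{ij}f_{ij}\,dx.
\]
Now $-Y\cdot Du\ge c/x_1$. For convex $f$ the limit is thus at least $c\int\operatorname{dist}(y,\p Z_j)^2\tr D^2f\,dy$, and Lemma \ref{convex}(iv) gives (S2).
\end{proof}

\section{Regularity up to the Guillemin faces of $P$}

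In this section $Z$ is any union of $(n-1)$-faces and $L$ is stable. Let $u_G=\sum l_i\ln l_i+\sum m_j\ln m_j$ and $A_G=-\p_i\p_ju_G^{ij}$. The functional $L_G(f)=\int u_G^{ij}f_{ij}$ is stable by Lemma \ref{convex}(iv). For $0<\ve\le1$, put
\[
A_\ve=(1-\ve)A+\ve A_G,\qquad L_\ve=(1-\ve)L+\ve L_G.
\]
Then $L_\ve$ is the functional of the problem \emph{without cusps} that has defining functions $l_i$, $m_j/\ve$ and right side $-A_\ve$. It is stable uniformly in $\ve$.

We first derive a priori estimates, independent of $\ve$, for a solution $u=u_\ve$ of that problem. Normalize it by $u\ge u(x_*)=0$ at a fixed point $x_*\in P$. Taking $f=u$ and $f=|x|^2$ in \eqref{ibp}, and using stability and Lemma \ref{convex}(i),(ii), we get
\begin{equation}\label{basic}
\int_Pu\,dx+\int_{\p P}u\,d\sigma+\int_P\tr(u^{ij})\,dx+\int_P(\ln w)^2dx\le C.
\end{equation}

\subsection{The $C^0$ estimate}
For small $\tau>0$ let $P^\tau=\{l_i>-\tau,\ m_j>0\text{ for all }i,j\}$, and define
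\begin{equation}\label{env}
g(p)=g_\tau(p)=\sup_{x\in P}\{u(x)+(p-x)\cdot Du(x)+\tau\ln w(x)\},\qquad p\in P^\tau.
\end{equation}
A point $x$ attaining the supremum is called a \emph{contact point} of $p$.

\begin{lemma}\label{abp}
\textup{(i)} Every $p\in P^\tau$ has a contact point. If $E\subset P^\tau$ is a Borel set and $\Gamma(E)$ is its set of contact points, then for every Borel function $\vartheta\ge0$,
\[
\int_E\vartheta(Dg)\,dp\le C\int_{\Gamma(E)}\vartheta(Du)\,dx.
\]

\textup{(ii)} $g(p)\le C\operatorname{dist}(p,\p P^\tau)^{-C}$.

\textup{(iii)} For $q<\infty$ and small $\rho>0$, the integral of $|Du|^q$ over $P\cap\{m_j\ge\rho\text{ for all }j\}$ is at most $C_q\rho^{-C_q}$. In particular $u\le C(\rho)$ on this set.
\end{lemma}

\begin{proof}
(i) The expression in \eqref{env} equals $p\cdot\xi-\Theta(\xi)$, where $\Theta=\phi-\tau\ln w$. In vertex coordinates, on the cone $\{\xi_1,\dots,\xi_n\le0\}$, it equals $\sum_k(p_k+\tau\sigma_k)\xi_k$ plus a bounded function. Here $\sigma_k=1$ for a Guillemin coordinate and $\sigma_k=\ve$ for a cusp coordinate. Hence it tends to $-\infty$ as $|\xi|\to\infty$, and the supremum is attained.

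At a contact point, $p=D\Theta$ and $D^2\Theta\ge0$. By \eqref{lap}, $\phi^{ij}\Theta_{ij}=n+\tau A_\ve\le C$. The arithmetic--geometric mean inequality gives $\det D^2\Theta\le Cw$. Also $Dg(p)=\xi$ wherever $g$ is differentiable. The assertion follows from the area formula and $w\,d\xi=dx$.

(ii) By (i), the contact set of a ball of radius $r$ in $P^\tau$ has measure at least $cr^n$. By \eqref{basic}, it contains a point with $\operatorname{dist}(x,\p P)\ge c'r^n$ and $|\ln w(x)|\le Cr^{-n}$. Lemma \ref{convex}(i) then shows that the ball contains a point where $g\le Cr^{-C}$. Apply this to small balls about the vertices of a simplex centered at $p$, and use the convexity of $g$.

(iii) For $x$ in this set, let $p$ range over $B_{c\rho}(x)$. By (ii),
\begin{equation}\label{expdecay}
u(x)+c\rho|Du(x)|+\tau\ln w(x)\le C\rho^{-C}.
\end{equation}
Thus $w\le e^{-c\rho|\xi|}$ once $|\xi|\ge C\rho^{-C}$. Integrate $|\xi|^qw\,d\xi$, and then apply Morrey's inequality with $q>n$.
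\end{proof}

\subsection{The weighted $W^{2,q}$ estimate}
Fix $c_1\in(0,1]$ and a small $s_0>0$. For $s_j\in(0,s_0]$, define
\[
Q=P\cap\{m_j>s_j\text{ for all }j\},\qquad u_Q=\sum_il_i\ln l_i+c_1\sum_j\varkappa(m_j/s_j),
\]
where $\varkappa(r)=(r-1)\ln(r-1)-r\ln r\ge-1-\ln r$. The polytope $Q$ has the same normal fan as $P$. Let $\psi$ be the Legendre transform of $u_Q$, and let $\omega_0=\sqrt{-1}\p\bar\p\psi$.

The curvature of $\omega_0$ is bounded independently of the $s_j$. Indeed, in adapted vertex coordinates $D^2u_Q=\mathsf h^{-1}+\mathsf b$. Here $\mathsf b\ge0$ is uniformly smooth, and $\mathsf h$ is diagonal with entries $x_k$ or $x_k(x_k-s_j)/c_1$. Hence $(u_Q^{ij})=\mathsf h(I+\mathsf b\mathsf h)^{-1}$ is uniformly smooth. The squared norm of the curvature is a constant multiple of $\p_k\p_lu_Q^{ij}\,\p_i\p_ju_Q^{kl}$ by \cite[Section 2]{D05}.

Regard the following as functions of $\xi$:
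\[
\varphi=\phi-\psi,\qquad H=\ln(\omega^n/\omega_0^n),\qquad T=\tr_{\omega_0}\omega,\qquad T'=\tr_\omega\omega_0.
\]
With $p=D\psi(\xi)\in Q$, we have $dx=e^Hdp$ and
\begin{equation}\label{philow}
\varphi(\xi)\ge u_Q(p)-u(p).
\end{equation}
The next lemma is a weighted form of the integral estimate in \cite{CC}.

\begin{lemma}\label{w2q}
There is $B>1/c_1$ with the following property. Let $q\ge1$, $\ve\le\min s_j$, and $V=\ln T-(q+1)(H+B\varphi)$. Then
\[
\int_Pe^{qV}dx\le C_q\int_Qe^{q(q+1)B(u-u_Q)}dp.
\]
The constants are independent of the $s_j$, and are unchanged if an affine function is added to $u$.
\end{lemma}

\begin{proof}
The Aubin--Yau inequality and \eqref{lap} give
\[
\Delta\ln T\ge\frac{\Delta_0H}T-CT',\qquad\Delta H\le C+CT',\qquad\Delta\varphi=n-T'.
\]
Put $J=qH+(q+1)B\varphi$. Since $\Delta_0\varphi\le T$, a large fixed $B$ yields
\begin{equation}\label{dV}
\Delta V\ge\frac{\Delta_0J}{qT}+(q+1)(T'-C_1).
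\end{equation}
Let $\eta$ be a cutoff vanishing near $Z$. We have $e^{qV}T^{-1}dx=e^{(q-1)V-J}dp$ and $|\nabla f|_0^2\le T|\nabla f|^2$. Integrating by parts with respect to $\omega_0$ and completing the square in $\nabla J$, we find
\[
\int\eta^2e^{qV}\frac{\Delta_0J}{qT}dx\ge-\frac1{4q}\int e^{qV}\big|(q-1)\eta\nabla V+2\nabla\eta\big|^2dx
\ge-\int e^{qV}\Big(\frac q2\eta^2|\nabla V|^2+2|\nabla\eta|^2\Big)dx.
\]
On the other hand,
\[
\int\eta^2e^{qV}\Delta V\,dx\le\int e^{qV}\Big(-\frac q2\eta^2|\nabla V|^2+2|\nabla\eta|^2\Big)dx.
\]
With \eqref{dV}, these give
\begin{equation}\label{cacc}
\int\eta^2e^{qV}(T'-C_1)\,dx\le2\int e^{qV}|\nabla\eta|^2dx.
\end{equation}

We next remove $\eta$. In this paragraph only, constants may depend on $u$ and the $s_j$. On a normal cone, $\varphi=\sum s_j|\xi_j|+O(1)$, with the sum over the cusp coordinates. The matrices $D^2\phi$ and $D^2\psi$ are comparable to diagonal ones. Both have entry $e^{\xi_k}$ for a Guillemin coordinate. For a cusp coordinate the entries are $e^{\ve\xi_j}$ and $e^{s_j\xi_j/c_1}$, respectively. Hence $H\ge-C$ and $\ln T\le\varphi/c_1+C$, so $e^V\to0$ at $Z$. Since $|\nabla m_j|^2\le Cm_j$, the cutoffs $\eta_s$ of Section 2 have bounded Dirichlet energy. The right side of \eqref{cacc} therefore tends to zero.

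It follows that $\int_Pe^{qV}dx\le2\int_{\{T'\le2C_1\}}e^{qV}dx$. Where $T'\le2C_1$, we have $H\ge-C$ and $T\le Ce^H$. There
\[
e^{qV+H}\le C_qe^{(1-q^2)H-q(q+1)B\varphi}\le C_q'e^{-q(q+1)B\varphi}.
\]
Now use \eqref{philow}.
\end{proof}

\subsection{Smoothness}
The following local estimate is due to Chen--Cheng \cite{CC} for constant $A$. We give the proof for variable $A$.

\begin{lemma}\label{local}
Let $\Omega'\Subset\Omega\subset\mathbb C^n$ be products of discs and annuli centered at $0$. Let $\phi$ be smooth, invariant and strictly plurisubharmonic in $\Omega$. Put $h=\ln\det(\phi_{i\bar j})$ and $T=\sum\phi_{i\bar i}$, and suppose that $\Delta h=-A(x)$. There is $q=q(n)$ such that, with $q'=q^2+q-1$, a bound
\[
\sup_\Omega|\phi|+\int_\Omega\big(T^qe^{-q'h}+e^{q'h}\big)\le\Lambda
\]
implies $(\phi_{i\bar j})\ge cI$ and $\|\phi\|_{C^k}\le C_k$ in $\Omega'$ for every $k$. The constants depend only on $\Lambda$, the domains, and bounds for $A$ and its derivatives.
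\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality and $T\ge e^{h/n}$, the functions $T$, $e^{\pm h}$ and $\sum\phi^{i\bar i}\le nT^{n-1}e^{-h}$ are bounded in $L^r$, with $r$ as large as we wish if $q$ is large. Since $\Delta e^{\pm h}\ge-Ce^{\pm h}$, Lemma \ref{moser} bounds $|h|$ locally. Testing the equation with $\eta^2h$ then bounds $|\nabla h|^2$ locally in $L^1$.

The Ricci tensor is $-h_{i\bar j}$, so Bochner's formula gives
\[
e^{-h/2}\Delta\big(e^{h/2}|\nabla h|^2\big)=\big|h_{,ij}+\tfrac12h_ih_j\big|^2+|h_{i\bar j}|^2-2\operatorname{Re}\langle\nabla A,\nabla h\rangle-\tfrac12A|\nabla h|^2,
\]
with norms taken in $\omega$. Also $\Delta T\ge\sum h_{k\bar k}\ge-T|h_{i\bar j}|$, and $|\nabla A|^2\le CT$ because $|\nabla x_k|^2=|z_k|^2\phi_{k\bar k}$. Thus $W=1+T+e^{h/2}|\nabla h|^2$ satisfies $\Delta W\ge-C(1+T)W$. By Lemma \ref{moser}, $W$ is locally bounded.

A plurisubharmonic function with bounded Laplacian and positive H\"older continuous Monge--Amp\`ere density satisfies an interior $C^{2,\alpha}$ estimate \cite{W}. Schauder estimates, applied alternately to the equations for $h$ and $\phi$, finish the proof.
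\end{proof}

These estimates transfer to $u$. For a disc factor, integrating $\p x_k/\p\xi_k=|z_k|^2\phi_{k\bar k}$ gives $x_k\approx|z_k|^2$. The map $(|z_k|^2)\mapsto x$ has Jacobian $e^h$, so its inverse has bounded derivatives. Since $u_k-\ln x_k=\ln(|z_k|^2/x_k)$, we obtain bounds for all derivatives of $u-\sum x_k\ln x_k$, with the sum over the disc factors. We also obtain the two-sided bound \eqref{cusp} on the corresponding set.

\begin{proof}[\textbf{The proof of Theorem \ref{second}}]
\emph{Step 1. Uniform estimates.} In a vertex chart, let $\Omega$ be given by $|z_k|<R$ for all $k$, and $|z_k|>1/R$ for the cusp coordinates. Take $c_1=1$ and $s_j=s_0$, and assume $\ve\le s_0$ if $Z\ne\emptyset$. Then $|\phi|\le C$ on $\Omega$, by $u\ge0$, \eqref{philow} and Lemma \ref{abp}(iii). Lemma \ref{w2q} bounds $\int_\Omega T^qe^{-q'h}$.

Apply Lemma \ref{abp}(ii) at the point $p$ with Guillemin coordinates $-(1-\nu)\tau$ and cusp coordinates $s_0$. This gives
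\begin{equation}\label{almost}
e^h\le C_\nu\prod_k|z_k|^{-2\nu}\quad\text{in }\Omega.
\end{equation}
With $\nu<1/q'$, Lemma \ref{local} applies. By convexity and Lemma \ref{abp}(iii), every point of a given compact subset of $\ol P\setminus Z$ lies in $\Omega$ for an adapted vertex and a uniform $R$.

\emph{Step 2. The case $Z=\emptyset$.} The set of $\ve\in[0,1]$ for which there is a solution contains $1$, and it is closed by Step 1. Openness is the standard argument of \cite[Section 2]{D08}. Use the H\"older spaces defined by the vertex charts, and consider
\[
(f,\ell)\longmapsto\Delta_{\phi+f}\ln\det D^2(\phi+f)+(A_\ve+\ell)(D\phi+Df),\qquad\ell\text{ affine}.
\]
At a solution, the linearization in $f$ is $\p_i\p_j(u^{ia}f_{ab}u^{bj})$ in the $x$ variables. In every chart it is elliptic with principal part $\Delta^2$. It is symmetric, with quadratic form $\int u^{ia}u^{jb}f_{ij}f_{ab}\,dx$. Its kernel and cokernel therefore consist of the affine functions of $x$. The implicit function theorem solves the equation for nearby $\ve$ with some $\ell$, and the solution is smooth by Schauder theory. Finally $\ell=0$, by \eqref{ibp} and because $L_\ve$ vanishes on affine functions.

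\emph{Step 3. The general case.} By Step 2, $u_\ve$ exists for each $\ve>0$. By Step 1, a subsequence converges as $\ve\to0$ to a solution $u$ with the stated regularity. Apply \eqref{ibp} for $u_\ve$ to $f=(C+|x|^2)(m_j+\ve)^{-1/2}$. Its Hessian is at least $(m_j+\ve)^{-1/2}I$ when $C$ is large, so
\[
\int_P(m_j+\ve)^{-1/2}\tr(u_\ve^{ij})\,dx\le C.
\]
Hence $u_\ve^{ij}\to u^{ij}$ in $L^1(P)$, and \eqref{weak} follows.
\end{proof}

\begin{remark}\label{limit}
The limit $u$ satisfies \eqref{basic} and Lemmas \ref{abp} and \ref{w2q}. Indeed, Step 1 shows that $\phi$ is smooth and strictly convex on $\R^n$, so $Du$ maps $P$ diffeomorphically onto $\R^n$. The bounds pass to the limit pointwise or by Fatou's lemma. Since $g$ is finite near each $p\in P^\tau$, contact points exist, and the rest of the proof of Lemma \ref{abp}(i) is unchanged.
\end{remark}

\section{Regularity up to the cusp faces of $P$}

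We now assume that the cusp faces are disjoint and that (S1) and (S2) hold. Let $u\ge0$ be the solution constructed above. Fix the cusp face $\Sigma=Z_1$, write $a=a_1(y)$, and use the coordinates $(x_1,y)$. Let $\chi(x_1)$ be a cutoff equal to $1$ near $\Sigma$, supported in a collar that meets only $\Sigma$ and the side faces. Then
\begin{equation}\label{twoineq}
\int u^{ij}(\chi f)_{ij}\le L(\chi f)\ \text{ for convex }f\in C(\ol P),\qquad L(\chi u)\le\int u^{ij}(\chi u)_{ij}.
\end{equation}
The first inequality follows from \eqref{weak} by mollification. For the second, note that $\chi(u_\ve-R)_+$ is convex when $R$ is large. Hence
\[
L_\ve(\chi\min(u_\ve,R))\le L_\ve(\chi u_\ve)=\int u_\ve^{ij}(\chi u_\ve)_{ij}.
\]
Let $\ve\to0$ and then $R\to\infty$.

\subsection{The energy of a boundary layer}
Let $b(y)$ be affine and positive on $\Sigma$. For a large constant $\kappa$, put
\[
X=b(y)e_1-\kappa x,\qquad\Phi_r(x)=x+rX(x),\qquad u_r(y)=u(\Phi_r(0,y)),\qquad S_\delta=\ol P\cap\{x_1<\delta b(y)\}.
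\]
The affine field $X$ points strictly inward on every $(n-1)$-face. So $\Phi_r(\ol P)\subset P$ for small $r>0$, and $u_r$ is a smooth convex function on $\Sigma$.

\begin{lemma}\label{layer}
For small $\delta>0$,
\begin{gather}
\int_{S_\delta}\ln w\,dx+L(u\mathbf 1_{S_\delta})\le C\delta,\label{energy}\\
\int_0^\delta L_1(bu_r)\,dr\le L(u\mathbf 1_{S_\delta})+C\delta.\label{slices}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1. Negligible terms.} Let $F=F_i$ be a side face and let $o$ be a point in the relative interior of $\Sigma$. For $\zeta\in F$ put
\[
\zeta_h=\zeta+h\,\frac{o-\zeta}{l_i(o)},\qquad U(h)=u(\zeta_h),\qquad h_*=\tfrac12l_i(o).
\]
Then $l_i(\zeta_h)=h$ and $dx=(1+O(h))\,dh\,d\sigma$. Convexity in $h$ and \eqref{basic} give
\begin{equation}\label{rays}
\int_FU(h)\,d\sigma\le C,\qquad U(h)\le U(0)+ChU(h_*)\qquad(0\le h\le h_*).
\end{equation}
The following quantities are $O(\delta)$.
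\begin{itemize}
\item[(a)] The integral of $u$ over the part of the collar within $C\delta$ of the side faces. This follows from \eqref{rays} with $o=0$.
\item[(b)] The integrals of $u$ over $\{|x_1-\delta b|\le C\delta^2\}$ with respect to $dx$ and $d\sigma$. To see this, average $2u(x)\le u(x+hY)+u(x-hY)$ over $0<h<c\delta$ and use \eqref{basic}.
\item[(c)] The integral of $|\ln w|$ over a set of measure $O(\delta^2)$, by \eqref{basic}.
\end{itemize}

\emph{Step 2. Projection to a side face.} Choose $o'$ in the relative interior of $F\cap\Sigma$. Take $o=-\nu o'$, with $\nu>0$ small and independent of $\kappa$. Let $\pi$ be the central projection from $o$ onto $\{l_i=0\}$, and let $\Pi_r=\pi\circ\Phi_r|_F$. At $r=0$ its velocity is
\[
X(\zeta)-\frac{X(l_i)}{l_i(o)}(o-\zeta)=\frac{\kappa\nu}{1+\nu}(o'-\zeta)+O(1),
\]
where $O(1)$ is independent of $\kappa$. On $F\cap\Sigma$ the first component of this velocity is $b>0$. For large $\kappa$ it also points strictly inward along the rest of $\p F$. Thus $\Pi_rF\subset F$ for small $r$. The set $F'=\Pi_\delta F$ lies in $\{x_1\ge\delta b-C\delta^2\}$, and $\sigma(F\setminus F')\le C\delta$.

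The map $(r,y)\mapsto\Pi_r(0,y)$ embeds $(0,\delta)\times(F\cap\Sigma)$ into $F\cap\{x_1\le\delta b+C\delta^2\}$, with $d\sigma=(1+O(\delta))\,b\,dr\,d\sigma_1$. By \eqref{rays} and (b),
\[
\int_0^\delta\!\!\int_{F\cap\Sigma}bu_r\,d\sigma_1dr\le\int_{F\cap S_\delta}u\,d\sigma+C\delta.
\]
The map $(r,y)\mapsto\Phi_r(0,y)$ has Jacobian $b+O(r)$. Its image for $0<r<\delta$ differs from $S_\delta$ only within the sets in (a) and (b). Summing over the side faces proves \eqref{slices}.

\emph{Step 3. Comparison with $u\circ\Phi_\delta$.} Let $f=u\circ\Phi_\delta-u$. By the concavity of $\ln\det$,
\[
\ln w-\ln w\circ\Phi_\delta\le u^{ij}f_{ij}+C\delta.
\]
On the support of $D\chi$, the functions $u^{ij}$ are smooth and $\int|f|\le C\delta$. So \eqref{twoineq} and an integration by parts give $\int\chi u^{ij}f_{ij}\le L(\chi f)+C\delta$. Changing variables and using \eqref{basic}, we obtain
\begin{equation}\label{compare}
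\int_{P\setminus\Phi_\delta P}\chi(\ln w-Au)\,dx+\int_{\p P}\chi(u-u\circ\Phi_\delta)\,d\sigma\le C\delta.
\end{equation}

For a side face $F=F_i$ let $\beta=X(l_i)>0$ and $\ell_r=l_i\circ\Phi_r^{-1}$. Define $h_r(\zeta)$ by $\ell_r(\zeta_{h_r})=0$. Then $h_r=r\beta+O(r^2)$ and $\p_rh_r=\beta+O(r)$. Up to gaps and overlaps of measure $O(\delta^2)$, the part of $P\setminus\Phi_\delta P$ in the collar is the union of $S_\delta$ and the layers $\{\zeta_h:\zeta\in F',\ 0<h<h_\delta\}$. By \eqref{rays} and (a)--(c), inequality \eqref{compare} becomes
\[
\int_{S_\delta}\ln w\,dx+L(u\mathbf 1_{S_\delta})+\sum_FI_F\le C\delta,
\]
where
\[
I_F=\int_{F'}\chi(\zeta)\Big[\int_0^{h_\delta}\ln w(\zeta_h)\,dh+U(0)-U(h_\delta)\Big]d\sigma.
\]
It remains to show that $I_F\ge-C\delta$.

\emph{Step 4. Cancellation on the side faces.} Fischer's determinant inequality gives
\[
\ln w\ge-\ln U''-\ln\det D^2_{\tan}u-C,
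\]
where $D^2_{\tan}$ is the Hessian along $\{l_i=h\}$. By \eqref{rays} and Lemma \ref{convex}(ii), the integral of $\ln_+\det D^2_{\tan}u(\zeta_h)$ over $F$ is bounded. Using $-\ln U''\ge\ln h-hU''$ and integrating in $h$, we find
\begin{equation}\label{IF}
I_F\ge\delta\ln\delta\int_F\chi\beta\,d\sigma-\int_{F'}\chi h_\delta U'(h_\delta)\,d\sigma-C\delta.
\end{equation}

Now apply \eqref{twoineq} to $f=\max(-\ell_r,0)$. The terms with derivatives of $\chi$ are $O(r^2)$, since $u^{kl}\p_ll_i=O(l_i)$ on their support. With $|\nabla\ell_r|^2=u^{kl}\p_k\ell_r\p_l\ell_r$, we get
\[
\int_F\chi\,|\nabla\ell_r|^2(\zeta_{h_r})\,d\sigma\le r\int_F\chi\beta\,d\sigma+Cr^2.
\]
The Cauchy--Schwarz inequality gives $U''(h_r)|\nabla\ell_r|^2\ge1-Cr$. Hence $\beta^2U''(h_r)\ge2\beta/r-|\nabla\ell_r|^2/r^2-C$. For a small fixed $r_0$ and $\delta\le r\le r_0$, it follows that
\[
\int_{F'}\chi\beta^2U''(h_r)\,d\sigma\ge\frac1r\int_F\chi\beta\,d\sigma-C-\frac{C\delta}r.
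\]
We have
\[
-U'(h_\delta)=-U'(h_{r_0})+\int_\delta^{r_0}U''(h_r)\,\p_rh_r\,dr.
\]
Here $U'(h_{r_0})\le CU(h_*)$ and $h_\delta\p_rh_r\ge\delta\beta^2(1-Cr)$. Therefore
\[
-\int_{F'}\chi h_\delta U'(h_\delta)\,d\sigma\ge\delta\ln\frac1\delta\int_F\chi\beta\,d\sigma-C\delta.
\]
The logarithms in \eqref{IF} cancel, and \eqref{energy} follows.
\end{proof}

\subsection{The asymptotic estimate in $L^1$}
For affine $\ell\ne0$, the function $\ell^2/a$ is convex. So (S2) gives
\begin{equation}\label{posdef}
L_1(a\ell)=2\int_\Sigma\ell\,dy,\qquad L_1(\ell^2)\ge2\int_\Sigma\frac{\ell^2}a\,dy>0.
\end{equation}

\begin{prop}\label{L1}
For small $s>0$,
\[
\int_{\{x_1<s\}}\big(|u+a\ln s|+\ln_+(w/s^2)\big)\,dx+\int_{\{x_1<s\}}|u+a\ln s|\,d\sigma\le Cs.
\]
\end{prop}

\begin{proof}
Take $b=a$, and put
\[
\bar a=\int_\Sigma a\,dy,\qquad V(r)=\int_\Sigma u_r\,dy,\qquad W(r)=V(r)+\bar a\ln r.
\]

\emph{Step 1. A lower bound for $W$.} Let $\ell_r=x_1\circ\Phi_r^{-1}$. Applying \eqref{twoineq} to $\max(-\ell_r,0)$ gives
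\[
\int_\Sigma|\nabla\ell_r|^2(\Phi_r(0,y))\,dy\le\tfrac12r^2L_1(a^2)+Cr^3=\bar ar^2+Cr^3.
\]
Since $\p_r^2u_r\,|\nabla\ell_r|^2\ge(a-Cr)^2$, we have $r^2\p_r^2u_r\ge2a-|\nabla\ell_r|^2/r^2-Cr$. Thus $W''\ge-C/r$. Integrating from $r_0$, we get
\begin{equation}\label{Wlow}
rW'(r)\le C,\qquad W(r)\ge-C.
\end{equation}
The function $V$ is convex, nonnegative and integrable, so $rV\to0$ and $r^2V'\to0$ as $r\to0$. Integrating by parts and using \eqref{Wlow}, we obtain
\begin{equation}\label{Vpp}
\int_0^\delta r^2V''dr\le C\delta+2\int_0^\delta W\,dr.
\end{equation}

\emph{Step 2. Control modulo affine functions.} By Fischer's inequality, $1/w\le C\,\p_r^2u_r\det D^2u_r$ at $\Phi_r(0,y)$. Let $\lambda$ be the constant in (S2), and write $\ln_-=\max(-\ln,0)$. Lemma \ref{convex}(ii) gives
\begin{equation}\label{logminus}
\int_\Sigma a\ln_-(w/r^2)\,dy\le\tfrac12r^2V''+\tfrac\lambda2\|u_r\|+C.
\end{equation}
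By (S2), $L_1(au_r)\ge2V+\lambda\|u_r\|$. Insert these two inequalities in Lemma \ref{layer}:
\[
\int_0^\delta\big(2W+\tfrac\lambda2\|u_r\|-\tfrac12r^2V''\big)dr\le C\delta.
\]
Together with \eqref{Wlow}--\eqref{logminus}, this yields, for all small $\delta$,
\begin{equation}\label{morrey}
\int_0^\delta\big(|W|+\|u_r\|+r^2V''\big)dr+\int_{\{x_1<\delta\}}\ln_-(w/\delta^2)\,dx\le C\delta.
\end{equation}
In particular $\int_\Sigma|\p_ru_r|\le C+\int_r^{r_0}V''\le C/r$.

Choose a value of $r$ in $(\delta/2,\delta)$ with $|W(r)|+\|u_r\|\le C$. Starting from that slice, we find an affine function $\ell^\delta(y)$ such that
\[
\Big|\int_\Sigma\ell^\delta dy\Big|\le C,\qquad\int_\Sigma|u_r+a\ln\delta-\ell^\delta|\,dy\le C+C|\ln(r/\delta)|\quad(0<r\le r_0).
\]
Taking $r=r_0$ shows that $|\ell^\delta|\le C|\ln\delta|$. Let $\tilde u=u+a\ln\delta-\ell^\delta$. For each fixed $R$, the last estimate and (a) give $\int_{\{x_1<R\delta\}}|\tilde u|\,dx\le C_R\delta$. By convexity, $\tilde u\ge-C_R$ on this set.

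\emph{Step 3. The affine part.} Apply \eqref{energy} with a general $b$. By \eqref{morrey} and \eqref{posdef},
\begin{align*}
\int_{S_\delta}\ln w\,dx&\ge2\delta\ln\delta\int_\Sigma b\,dy-C\delta,\\
L\big((\ell^\delta-a\ln\delta)\mathbf 1_{S_\delta}\big)&=\delta L_1(b\ell^\delta)-2\delta\ln\delta\int_\Sigma b\,dy+O(\delta^2|\ln\delta|).
\end{align*}
Consequently
\[
L_1(b\ell^\delta)+\frac1\delta\int_{S_\delta}|\tilde u|\,d\sigma\le C_b.
\]
We know that $L_1(a\ell^\delta)=2\int\ell^\delta$ is bounded. Take $b=a\pm\ell$, where $\ell$ runs over a basis of small affine functions. Then each $L_1(\ell\ell^\delta)$ is bounded, so $|\ell^\delta|\le C$ by \eqref{posdef}. This proves both bounds for $u+a\ln s$.

Finally, apply \eqref{twoineq} to $f=(2+|y|^2-x_1/s)_+^2$, for which $L(f)\le Cs$. It shows that $s^{-2}u^{11}+\sum_{k\ge2}u^{kk}$ has integral at most $Cs$ over $\{x_1<s\}$. The bound for $\ln_+(w/s^2)$ follows.
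\end{proof}

\subsection{The pointwise asymptotic estimate}
For large integers $k\ge k_0$, equip the strip $P_k=P\cap\{e^{-k-1}<x_1\le e^{-k}\}$ with the measure $d\mu_k=e^kdx$. On $P_k$ define
\[
\theta=e^{-k}|\p_1u|,\qquad\mathcal N=1+|u-ka|+|D_y(u-ka)|+\theta+\ln_+(e^{2k}w).
\]

\begin{lemma}\label{moments}
There is $q>1$ such that $\int_{P_k}(\mathcal N+\theta^q)\,d\mu_k\le C$ for all $k\ge k_0$.
\end{lemma}

\begin{proof}
Let $s=e^{-k}$ and $\hat u=u-ka$. By Proposition \ref{L1} and Lemma \ref{convex}(iii), $\hat u$ is bounded in $W^{1,1}$ in the variables $(x_1/s,y)$ on a slightly larger strip. This bounds $\int\mathcal N\,d\mu_k$, and it bounds $\hat u$ in $L^{n/(n-1)}$. By convexity on the segments with endpoints $x\pm csY(x)$, the function $sY\cdot D\hat u$ is also bounded in $L^{n/(n-1)}(\mu_k)$.

Now $\theta\le|sY\cdot D\hat u|+Cs|D_y\hat u|$. The last term is $O(s)$ in $L^1(\mu_k)$, and it is $O(s^{-C})$ in $L^2(\mu_k)$ by Lemma \ref{abp}(iii). By interpolation it is bounded in $L^q(\mu_k)$ for $q$ close to $1$.
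\end{proof}

Let $\Sigma^\tau$ be the relative interior of the face $\{x_1=0\}$ of $P^\tau$. It is a neighborhood of $\Sigma$ in that hyperplane. Choose $\tau$ so small that $a\ge4\tau$ on $\Sigma^\tau$, and put
\[
G(t,y)=g(e^{-t},y)-(a(y)-2\tau)t.
\]

\begin{prop}\label{point}
For each compact $K\subset\Sigma^\tau$ there are $t_0$ and $C$ such that $G\le C$ on $[t_0,\infty)\times K$. Moreover, $|u+a\ln x_1|\le C$ near $\Sigma$.
\end{prop}

\begin{proof}
Fix $t_0$ so large that $[0,e^{-t_0}]\times K$ meets no face of $P^\tau$ other than $\{x_1=0\}$.

\emph{Step 1.} We claim that there is $\gamma>0$ such that, for $t\ge t_0$ and all large $R$,
\begin{equation}\label{drift}
\int_t^{t+1}\!\!\int_K\mathbf 1_{\{G>R\}}(\p_tG+\tau)_+\,dy\,dt'\le CR^{-\gamma}.
\end{equation}
Since $a\ge4\tau$, we have $\p_tG+\tau\le-e^{-t'}\p_1g-\tau$ at $p=(e^{-t'},y)$. Let $\Gamma$ be the set of contact points of those $p$ where $g$ is differentiable and the integrand is positive. By Lemma \ref{abp}(i), the left side of \eqref{drift} is at most $C\int_\Gamma|\p_1u|\,dx$.

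Suppose that $p$ has a contact point $x$ with $x_1>e^{-k_0}$. Then $p'=(p+x)/2$ lies in a fixed compact subset of $P^{\tau/2}$, and
\[
g_\tau(p)\le2g_{\tau/2}(p')-u(x)\le C.
\]
For large $R$ we therefore have $\Gamma\subset\bigcup_kP_k$. Write $\Gamma_k=\Gamma\cap P_k$ and $j=k-t$. We must estimate $\sum_k\int_{\Gamma_k}\theta\,d\mu_k$.

At a contact point in $P_k$, definition \eqref{env} gives
\[
G(t',y)\le C\mathcal N+e^{-t'}\p_1u+(a(y)-2\tau)(k-t').
\]
On $\Gamma_k$ we also have $-e^{-t'}\p_1u\ge\tau$. Hence
\[
e^j\theta\ge\tau,\qquad R+e^{j-1}\theta\le C(\mathcal N+j_+)\qquad\text{on }\Gamma_k.
\]
If $j\le0$, then $\mathcal N\ge c\max(R,e^{|j|})$ on $\Gamma_k$, so $\mu_k(\Gamma_k)\le CR^{-1/2}e^{-|j|/2}$. If $j>0$, then
\[
\int_{\Gamma_k}\theta\,d\mu_k\le C(1+j)e^{-j},\qquad\mu_k(\Gamma_k)\le C(1+j)/R.
\]
In both cases Lemma \ref{moments} also gives $\int_{\Gamma_k}\theta\,d\mu_k\le C\mu_k(\Gamma_k)^{1-1/q}$. Combining these bounds, we get $\int_{\Gamma_k}\theta\,d\mu_k\le CR^{-\gamma}e^{-\gamma|j|}$. Summing over $k$ proves \eqref{drift}.

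\emph{Step 2.} Extend $G$ by $G(t,y)=G(t_0,y)$ for $t<t_0$. For large $R$, inequality \eqref{drift} then holds for all $t$. Fix $t_1$, and put
\[
R_i=2^iR,\qquad I_i=[t_1-3R_i/\tau,\ t_1]\qquad(i\ge0).
\]
Suppose that $G(t_1,y)>2R$. Let $i$ be the largest index for which $G(t',y)>2R_i$ at some $t'\in I_i$. Then $G(\cdot,y)\le4R_i$ on $I_{i+1}$, which contains $I=[t'-3R_i/\tau,t']$.

If $G(\cdot,y)\le R_i$ somewhere in $I$, then it rises from $R_i$ to $2R_i$ within $I$. Otherwise $G(\cdot,y)>R_i$ throughout $I$, and $\int_I(\p_tG+\tau)\ge-2R_i+3R_i$. In either case
\[
\int_{I_{i+1}}\mathbf 1_{\{G>R_i\}}(\p_tG+\tau)_+\,dt\ge R_i.
\]
By \eqref{drift} and Chebyshev's inequality,
\[
|\{y\in K:G(t_1,y)>2R\}|\le C\sum_iR_i^{-\gamma}\le CR^{-\gamma}.
\]
Apply this to a compact neighborhood of $K$. If the convex function $G(t_1,\cdot)$ exceeded $2R$ at a point of $K$, it would do so on a half-ball of fixed radius. This is impossible for large $R$, independently of $t_1$.

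\emph{Step 3.} Rescale by setting
\begin{equation}\label{rescale}
\hat x_1=x_1/s,\qquad\hat u=u+a\ln s,\qquad\hat w=w/s^2.
\end{equation}
The envelope \eqref{env} of $\hat u$ is $\hat g=g+(a-2\tau)\ln s$. By Step 2, it is bounded above on each compact subset of $(0,\infty)\times\Sigma^\tau$, uniformly for small $s$. As in \eqref{expdecay}, we get $\hat u+c|D\hat u|+\tau\ln\hat w\le C$ on $\{1\le\hat x_1\le2\}$. By Proposition \ref{L1}, $\hat u$ is bounded below and bounded in $L^1$ there. Morrey's inequality now bounds $\hat u$, as in Lemma \ref{abp}(iii).
\end{proof}

\subsection{Smoothness up to the cusp faces}

\begin{proof}[\textbf{The proof of Theorem \ref{main}}]
By Proposition \ref{nec} and Theorem \ref{second}, it remains to prove \eqref{cusp} and \eqref{expansion} near $\Sigma$.

Replace $a$ in \eqref{rescale} by $\tilde a=a(y)+\kappa x_1$, with $\kappa$ so large that $\tilde a>0$ on $\ol P$. This changes $\hat u$ only by the negligible linear term $\kappa(s\ln s)\hat x_1$. Choose $c_1\le1$ with $\tilde a\ge2c_1$. Apply Lemma \ref{w2q} to $\hat u$, with $s_1=s$ and all other $s_j=s_0$. On $Q$, Proposition \ref{point} gives $\hat u\le C-2c_1\ln\hat x_1$, while $u_Q\ge-C-c_1\ln\hat x_1$. Since $c_1q(q+1)B>2$, we obtain
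\begin{equation}\label{final}
\int e^{qV}d\hat x_1dy\le C_q\int_1^\infty\hat x_1^{-2}d\hat x_1\le C_q.
\end{equation}

Use rescaled vertex coordinates at a vertex of $\Sigma$, and let
\[
\Omega=\{-R<\hat\xi_1<-1/R,\ \ |z_k|<R\text{ for }k\ge2\}.
\]
We check the hypotheses of Lemma \ref{local} on $\Omega$, uniformly for small $s$.
\begin{itemize}
\item As $s\to0$, the potential $u_Q$ converges to the sum of $c_1\varkappa(\hat x_1)$ and a Guillemin potential of $\Sigma$. The difference tends to zero smoothly on compact subsets of the chart. Since $\varkappa'$ maps $(1,\infty)$ onto $(-\infty,0)$, the function $\psi$ is bounded on $\Omega$, and $\omega_0$ is uniformly comparable to the Euclidean metric there.
\item We have $\hat u\ge-C-C\ln_+\hat x_1$ on $P$. So its Legendre transform $\hat\phi$ is bounded above on $\Omega$. It is bounded below by \eqref{philow}.
\item Estimate \eqref{final} now bounds $\int_\Omega T^qe^{-q'h}$. The bound for $\hat g$ gives \eqref{almost}, and hence bounds $\int_\Omega e^{q'h}$.
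\end{itemize}
Thus $\hat\phi$ satisfies uniform estimates of all orders on compact subsets of $\Omega$.

By Proposition \ref{point} and convexity, each point with $1\le\hat x_1\le2$ satisfies $-C\le\hat\xi_1\le-1/C$ and $\xi_k\le C$ for $k\ge2$, in adapted coordinates. It therefore lies in a fixed compact subset of $\Omega$ if $R$ is large. Transferring the estimates to $\hat u$ and scaling back proves \eqref{cusp} and \eqref{expansion}.
\end{proof}

\begin{proof}[\textbf{The proof of Corollary \ref{cor1}}]
Conditions (ii) and (iii) say exactly that (S2) holds with the constants $a_j=2/(A_j-A)$. For constant $a$ we may take $\tilde a=a$ in the last proof, so that $\hat\xi_1=s\ln|z_1|^2$ and the other $\xi_k$ are unchanged. The charts $\Omega$ are then the usual quasi-coordinates along $D$. We have shown that in these charts the metric is uniformly Euclidean and $\phi+a\ln|\xi_1|$ is bounded with all derivatives. This is the definition of Poincar\'e type in \cite{Au}.

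Conversely, an invariant metric of Poincar\'e type has $D^2\phi\approx\operatorname{diag}(\xi_1^{-2},e^{\xi_2},\dots,e^{\xi_n})$ near $D$. Integration gives $x_1\approx1/|\xi_1|$ and $x_k\approx e^{\xi_k}$, so \eqref{cusp} holds. If the metric is extremal, Proposition \ref{nec} gives (S1) and (S2). Fix $\xi_2,\dots,\xi_n$ and let $\xi_1\to-\infty$. Then $y$ stays in a compact subset of the interior of $Z_j$, and $D_yu$ stays bounded. Hence $a_j=\lim u/|\ln x_1|$ is constant. (The necessity of the conditions on the divisor goes back to \cite{Au,AAS}.)
\end{proof}

\begin{proof}[\textbf{The proof of Corollary \ref{cor2}}]
Choose coordinates, rescaling $m_j$ if necessary, in which $Z_j=[0,1]$. For affine $\ell\ne0$, apply (S1) to $(s|\ell(y)|-x_1)_+$ and let $s\to0$. This gives $L_j(\ell^2)>0$. So there is a unique affine $a$ with $L_j(a\ell)=2\int\ell$ for all affine $\ell$, and $2\int a=L_j(a^2)>0$.

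If $a(0)\le0$, then $a(1)>0$ and
\[
1=L_j(a(1-y))=a(0)L_j((1-y)^2)-a(1)\int_0^1Ay(1-y)\,dy\le0,
\]
a contradiction. Thus $a(0)>0$, and likewise $a(1)>0$. Finally, let $f$ be convex with $f(0)=f(1)=0$. Then
\[
L_j(af)-2\int f=\int(aA+2)|f|\ge2\|f\|,
\]
which is (S2). A constant $A$ is positive because $L(1)=0$, so the last assertion follows from Theorem \ref{main}.
\end{proof}

\section{Appendix: Two calculus lemmas}

\begin{lemma}\label{convex}
Let $f$ be convex on a bounded polytope $\Omega\subset\R^m$, and let $d=\operatorname{dist}(\cdot,\p\Omega)$. In \textup{(ii)} and \textup{(iv)} assume that $f\in C^2(\Omega)$.
\begin{itemize}
\item[(i)] $f\ge-C\int|f|$ and $|f|+|Df|\le Cd^{-m-1}\int|f|$. If $f\ge f(x_*)=0$ at a fixed interior point, then $\int f\le C\|f\|$.
\item[(ii)] $\int|D^2f|^\gamma\le C\|f\|^\gamma$ for $\gamma=1/(m+3)$.
\item[(iii)] $\int|Df|\le C\int_{\p\Omega}|f|+C\int|f|$.
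\item[(iv)] $\|f\|\le C\int d^2\tr D^2f$.
\end{itemize}
\end{lemma}

\begin{proof}
The pointwise bounds in (i) follow from the mean value inequality and supporting planes. Apply them to $f-\ell$, where $\int|f-\ell|=\|f\|$. If $f\ge f(x_*)=0$, they give $\ell(x_*)\le C\|f\|$, and $\ell\ge-C\|f\|$ near $x_*$. Hence $|\ell|\le C\|f\|$, which completes (i).

By (i), $\int_{\{r<d<2r\}}\tr D^2f\le Cr^{-m-1}\|f\|$. H\"older's inequality and summation over dyadic $r$ give (ii).

For (iii), the variation of $f$ on a chord is at most the sum of its endpoint values minus $2\inf f$. Integrate over parallel chords.

For (iv), use the Hardy--Poincar\'e inequality $\inf_c\int d^k|h-c|\le C\int d^{k+1}|Dh|$, first with $k=1$ for $Df$ and then with $k=0$.
\end{proof}

\begin{lemma}\label{moser}
In the notation of Lemma \ref{local}, suppose that $T$, $\sum\phi^{i\bar i}$ and $e^{\pm h}$ are bounded in $L^r(\Omega)$, with $r=r(n)$ large. If $W>0$ is smooth and $\Delta W\ge-C(1+T)W$, then $\sup_{\Omega'}W\le C'\int_\Omega W$.
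\end{lemma}

\begin{proof}
For $k\ge1$, multiply the inequality by $\eta^2W^{2k-1}e^h$ and integrate:
\[
\int\eta^2|\nabla W^k|^2e^h\le Ck\int\big((1+T)\eta^2+|\nabla\eta|^2\big)W^{2k}e^h.
\]
Fix $\nu>0$ such that the Sobolev conjugate of $2-\nu$ in $\R^{2n}$ exceeds $2+\nu$. For large $r$, H\"older's inequality gives
\[
\|D(\eta W^k)\|_{L^{2-\nu}}\le C\sqrt k\,\|\eta\|_{C^1}\|W^k\|_{L^{2+\nu}(\operatorname{supp}\eta)}.
\]
Moser iteration and the usual interpolation down to $L^1$ complete the proof.
\end{proof}

\end{document}
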